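\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\ff}{\mathbf f}
\newcommand{\Fr}{\mathrm{fr}}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\el}{el}
\DeclareMathOperator{\Fl}{Fl}

\title[Infinitely many CMC boundaries with volume constraint]{Infinitely many constant mean curvature boundaries with a small volume constraint\\ in dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a closed Riemannian manifold of dimension $N\ge4$ contains, for every sufficiently small $V>0$, infinitely many smooth domains of volume $V$ whose boundary has constant mean curvature. In these dimensions this settles Yau's conjecture for CMC boundaries in the small volume regime, with no genericity assumption on the metric and no upper bound on $N$. The domains consist of small balls joined by Delaunay necks. Most of the balls form weak chains stretched across rigid geodesic nets, like the strings of a harp. The proof combines a gluing construction with degree theory.
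\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Boundaries with constant mean curvature (CMC) are the critical points of area among hypersurfaces that enclose a given volume. They are the sharp interface counterpart of solutions of the Van der Waals-Cahn-Hilliard equation with volume constraint; see \cite{HT00} for the passage to the limit and \cite{PR03} for the converse. Benci, Nardulli, Osorio Acevedo and Piccione \cite{BNOP22} proved that this equation has at least $\cat(M)+1$ solutions on a closed manifold $M$ when the volume and the temperature parameter are small. Their declared objective is to find CMC boundaries, and they single out an unproved version of Yau's conjecture: $M$ should contain \emph{infinitely many} CMC boundaries that enclose a prescribed volume.

For minimal hypersurfaces in dimensions $3\le N\le7$, Yau's conjecture was proved by Song \cite{Son23}, building on the work of Marques and Neves \cite{MN17}. The proof rests on the symmetry between a region and its complement. A volume constraint destroys this symmetry unless the volume is exactly half that of $M$. In that case Mazurowski and Zhou \cite{MZ24} obtained infinitely many CMC boundaries for $3\le N\le7$, when the metric is generic or has positive Ricci curvature; see \cite{Tal26} for the conjecture for arbitrary metrics. For small volumes the known solutions include perturbed geodesic spheres \cite{Ye91,Nar09}, of which there are at least $\cat(M)$ by Pacard and Xu \cite{PX09}. The min-max results of \cite{ZZ19,Dey23} prescribe the mean curvature and do not control the volume. Gluing constructions along submanifolds and geodesics \cite{MP05,BM12} give infinite families, but the enclosed volume tends to zero along them.

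In this paper we prove the conjecture for small volumes, the regime of \cite{BNOP22}, for every metric and every dimension $N\ge4$. The hypersurfaces are smooth and embedded, also for $N\ge8$. They are not connected.

Our domains consist of balls of radius $r\to0$. To keep the volume fixed we need about $r^{-N}$ balls, each pushed by the curvature of $M$ with a force of order $r^3$ (in units of length $r$). The difficulty is to hold them all in equilibrium without overlaps. A chain of $1/r$ balls under tension $r$ is deflected by this force by a bounded number of radii. We call such a chain a \emph{string}. Moreover, $1/r$ strings exert a bounded total force, so that one net of chains under tension of order one can carry them. The net and its strings form a \emph{harp}, which is dense in a piece of surface. There is room in $M$ for about $r^{2-N}$ parallel harps, and together they fill a fixed volume. The harps are only a bounded number of radii apart, so we must locate each ball up to a bounded number of radii. This is the main estimate of the paper.

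Several tools come from earlier work. Realizing a balanced graph by chains of spheres is due to Kapouleas \cite{Kap90}, and in higher dimension to Breiner and Kapouleas \cite{BK21}. Chains in Riemannian manifolds were studied by Butscher and Mazzeo \cite{BM12}. The flux is that of Korevaar, Kusner and Solomon \cite{KKS89}, and the analysis of small necks in weighted spaces follows Mazzeo and Pacard \cite{MP01}. Fitting an integer number of building blocks on each edge of a network appears in \cite{Kap90} and \cite{AMPW16}. The interplay of rigidity and positive tension is standard for tensegrities \cite{CW96}.

Section~\ref{sec:main} states the result. Section~\ref{sec:prel} recalls Delaunay hypersurfaces and constructs the nets. Section~\ref{sec:harp} contains the gluing, the main estimate and the proof of the theorem. Section~\ref{sec:open} records what is left open.

\section{Formulation of the problem and main results}\label{sec:main}
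Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $N=n+1$. Given $V>0$, we look for open sets $\Omega\subset M$ with smooth embedded boundary such that
\begin{equation}\label{eq:P}
H_{\partial\Omega}\ \text{ is constant on }\partial\Omega,\qquad \vol_g(\Omega)=V.
\end{equation}
Here $H$ is the sum of the principal curvatures, so the boundary of the unit ball of $\R^N$ has $H=n$. The constant is the same on all components of $\partial\Omega$.

\begin{theorem}\label{thm:main}
Let $N\ge4$. There exists $V^*=V^*(M,g)>0$ with the following property. For every $V\in\left]0,V^*\right[$ there is $c>0$ such that, for every sufficiently large $H_0$, Problem \eqref{eq:P} has at least $\exp(cH_0^{N-2})$ distinct solutions with $|H_{\partial\Omega}-H_0|<1$.
\end{theorem}

Letting $H_0\to\infty$, and passing to complements, we obtain the following.

\begin{corollary}
If $N\ge4$ and $V\in\left]0,V^*\right[$, then $M$ contains infinitely many pairwise non-congruent embedded CMC boundaries that enclose volume $V$. The same holds for the volume $\vol_g(M)-V$.
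\end{corollary}

\subsection*{Notations and terminology}
From now on $n\ge3$. We denote by $SM$ the unit tangent bundle and by $\K$ the space of Killing fields, which may be trivial. Vectors at nearby points are compared by parallel transport. We write $A\asymp B$ if $A/B$ lies between two positive constants.

\section{Geometric preliminaries}\label{sec:prel}
\subsection{Delaunay hypersurfaces}
For small $f>0$ let $t(f)\asymp f^{1/(n-1)}$ be the smallest positive root of $t^{n-1}-t^n=f$. The Delaunay hypersurface of flux $f$ is the periodic rotational hypersurface of $\R^N$ with $H=n$ whose profile, from a waist $\varrho=t(f)$ to the next bulge, solves
\[
\frac{dz}{d\varrho}=\Gamma(\varrho+f\varrho^{1-n}),\qquad \Gamma(w)=\frac w{\sqrt{1-w^2}}.
\]
Let $p(f)$ be its period and $\mathcal V(f)$ the volume enclosed by one period. We use the following standard facts; see \cite{BK21}.
\begin{enumerate}[(D1)]
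\item $p(f)\to2$ as $f\to0$, $p'(f)\asymp t(f)/f$, and $|\mathcal V'(f)|\le C$.
\item Put the center of a bulge at $0$ and the centers of the adjacent waists at $\pm\frac12p(f)e$, and set $F=fe$. At distance $\rho\ge3t(f)$ from the axis, the part between the waists is the radial graph of $1+U_F$ over the unit sphere, with $|\nabla^kU_F|\le C_kf\rho^{2-n-k}$. Moreover $U_{-F}=U_F$, and away from $\pm e$ the function $U_F$ is Lipschitz in $F$ in every $C^k$ norm.
\item Dilated by $1/t(f)$ about the center of a waist, the hypersurfaces converge to a catenoid. The Jacobi fields of the catenoid that tend to zero at both ends come from translations orthogonal to the axis. They decay like $\rho^{1-n}$.
\item Let $\gamma$ be a cross-section, spanned by a disc $D$. Let $\nu_\gamma$ be the conormal of $\gamma$ and $\nu_D$ the normal of $D$, both oriented like $e$. Then
\[
\Fl(\gamma,Y):=\frac1{|S^{n-1}|}\Big(\int_\gamma\langle\nu_\gamma,Y\rangle-n\int_D\langle\nu_D,Y\rangle\Big)=\langle F,Y\rangle
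\]
for every constant vector field $Y$.
\end{enumerate}
For (D1) and (D2), note that the part $\varrho\ge\frac12$ depends smoothly on $f$ down to $f=0$. On the rest, the substitution $\varrho=ts$ gives $dp/dt\to2\int_1^\infty\Gamma(s^{1-n})\,ds$, which is finite since $n\ge3$.

The \emph{force law} is the map $\ff$ defined by $\ff\big(p(f)e\big)=fe$ for unit vectors $e$. Let $y=p(f)e$ and $y_0=p(f_0)e_0$ form an angle $\theta$. Then
\begin{equation}\label{eq:mono}
\langle\ff(y)-\ff(y_0),y-y_0\rangle=(f-f_0)(|y|-|y_0|)+(f|y_0|+f_0|y|)(1-\cos\theta),
\end{equation}
which is positive for $y\ne y_0$. If $\frac12\le f/f_0\le2$ and $\theta^2\le t(f_0)$, then (D1) gives, with constants depending only on $n$,
\begin{equation}\label{eq:coer}
\langle\ff(y)-\ff(y_0),y-y_0\rangle\asymp f_0\Big(|y-y_0|^2+\frac{\langle y-y_0,e_0\rangle^2}{t(f_0)}\Big).
\end{equation}

\subsection{Rigid nets}
Fix $\ell>0$ much smaller than the injectivity radius. Consider a finite graph in $M$ whose edges are short geodesics, and let $e_{vw}$ be the unit vector at $v$ pointing to $w$. The \emph{elongation} of the edge $vw$ under a displacement $u=(u_v)$ is
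\[
\el_{vw}(u)=-\langle u_v,e_{vw}\rangle-\langle u_w,e_{wv}\rangle .
\]
It vanishes if $u$ is the restriction of a Killing field. The graph is \emph{rigid} if all elongations vanish only for such $u$. Tensions $T_{vw}>0$ are \emph{balanced} if $\sum_wT_{vw}e_{vw}=0$ at every vertex.

By duality, for a rigid graph the linear map from tensions to the resulting forces is onto the annihilator of $\K$. Hence a rigid graph with balanced tensions can absorb any small system of forces annihilating $\K$, by a small change of the tensions. If no nonzero Killing field vanishes at all vertices, the graph also stays rigid and can be balanced after a small motion of its vertices.

We call $(x,\alpha),(x',\alpha')\in SM$ \emph{compatible} if $\ell<d(x,x')<2\ell$, $|\langle e_{xx'},\alpha\rangle|<\frac1{10}$ and $|\langle e_{x'x},\alpha'\rangle|<\frac1{10}$.

\begin{lemma}\label{lem:farkas}
Let $X\subset SM$ be a sufficiently dense finite set. If $\el_{vw}(u)\ge0$ for all compatible pairs in $X$, then $u$ is the restriction of a Killing field.
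\end{lemma}
\begin{proof}
Otherwise there are counterexamples $u^k$ on sets $X_k$ that become dense. Extend $u^k$ to $SM$, constant on Voronoi cells. Subtracting a Killing field and scaling, we may assume that $u^k\perp\K$ in $L^2(SM)$ and $\max|u^k|=1$. A weak$^*$ limit $u\perp\K$ has $\el(u)\ge0$ on almost every compatible pair.

Parametrize these pairs by $(x,e)\in SM$, the length $s$, and $\alpha,\alpha'$. The set of directions $e$ allowed for a given $\alpha$ is symmetric, and the geodesic flow preserves the Liouville measure. So the integral of $\el(u)$ is zero, and $\el(u)=0$ almost everywhere. Thus $\langle u(x,\alpha),e\rangle$ does not depend on the choice of $\alpha$ with $|\langle e,\alpha\rangle|<\frac1{10}$. Any two such bands of directions meet in a nonempty open set, so $u=u(x)$. Then $\langle u(x),e\rangle$ is invariant under the geodesic flow. Hence $u$ is a Killing field, and $u=0$.

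Choose $v_k$ with $|u^k_{v_k}|=1$, and let $v_k\to(x,\alpha)$ and $u^k_{v_k}\to z$. Average $\el_{v_kw}\ge0$ over $w$ in a small open set of points compatible with $(x,\alpha)$. Since $u^k\rightharpoonup0$, we get $\langle z,e\rangle\le0$ for all $e$ in the band of $\alpha$. This forces $z=0$, a contradiction.
\end{proof}

A \emph{net} is an embedded finite graph with $C^{1,1}$ edges $\gamma$, parametrized by arclength, that carry a positive tension $T$. The next proposition provides the frames of our harps.

\begin{proposition}\label{prop:net}
For every small $\ell$ there are $\epsilon_0>0$, an interval $I=[s_0,2s_0]$, and nets $\mathcal N(\omega,\epsilon)$ with $T\le1$, depending smoothly on $\omega\in\R^{N-2}$, $|\omega|\le\epsilon_0$, and on $\epsilon\in[0,\epsilon_0]$, with the following properties.
\begin{enumerate}[(i)]
\item The vertices have valence three and angles at least $80^\circ$, and the edges have length at most $3\ell$. There are two distinguished edges $\gamma_1,\gamma_2$, the \emph{receivers}. For $s\in I$, the geodesic from $\gamma_1(s)$ to $\gamma_2(s)$ has length at most $\ell$ and meets both at angles between $80^\circ$ and $100^\circ$. The union of these geodesics is the \emph{sail}.
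\item The tensions are balanced at the vertices. All other edges are geodesics with constant tension, and $\nabla_s(T\gamma_i')=-\epsilon\mathbf 1_I\,e_{\gamma_i(s)\gamma_{3-i}(s)}$ for $i=1,2$.
\item Parametrize the union of net and sail by a fixed $2$-complex $\mathcal C$. Then the map $\mathcal C\times\{|\omega|\le\epsilon_0\}\to M$ is bi-Lipschitz onto its image, uniformly in $\epsilon$.
\item There is a set of \emph{marked} vertices on which no nonzero Killing field vanishes identically. If a vector field $u$ along the net satisfies $\sum_{\rm marked}\langle u,\xi\rangle=0$ for all $\xi\in\K$, then
\[
\int T|u|^2\le100\,\ell^2\mathcal Q(u),\qquad\sup|u|^2\le C\mathcal Q(u),
\]
where $\mathcal Q(u)=\int T\big(|\nabla_su|^2+\epsilon_0^{-1}\langle\nabla_su,\gamma'\rangle^2\big)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: a rigid graph.} By Poincar\'e recurrence we can take $X$ in Lemma~\ref{lem:farkas} to consist of recurrent vectors with distinct base points. Join the compatible pairs by \emph{light} edges. The graph is rigid, and Stiemke's theorem of the alternative gives positive balanced tensions. We take $X$ so dense that two edges at some vertex $v_*$ form an angle less than $\frac1{10}$, and that for every point of $SM$ the directions to the compatible points of $X$ positively span the tangent space, with a uniform constant.

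Let $A$ be $2000$ times the sum of the tensions. For each $(x,\alpha)\in X$, follow the geodesic until it returns very close to $(x,\alpha)$. Cut it into segments of length between $\ell$ and $2\ell$, and move the last endpoint to $x$. Give the edges of this closed polygon the tension $A$ and call them \emph{heavy}. They are balanced except for two arbitrarily small forces. Regard each new vertex, with its tangent direction, as a point of $SM$. Join it by light edges to the compatible points of $X$, with positive tensions that balance it. The sum of all these tensions can be made arbitrarily small. The remaining forces act on $X$, are small, and annihilate $\K$, so they can be absorbed.

We obtain a rigid balanced graph. Every vertex has an axis $\alpha$, two heavy edges with directions $e_\pm$ within an angle $10^{-3}$ of $\pm\alpha$, and light edges with $|\langle e,\alpha\rangle|<\frac1{10}$ and total tension less than $10^{-3}A$. After a generic small motion of the vertices, the graph is embedded and any three edge directions at a vertex are linearly independent. Finally we scale all tensions so that their sum is less than $\frac12$.

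\emph{Step 2: a model for splitting a vertex.} In the tangent space at a vertex, order the light directions $e_1,\dots,e_k$ so that $\langle e_j,\alpha\rangle$ is nondecreasing. Put
\[
\tau_0=-T_-e_-,\qquad\tau_j=\tau_{j-1}-T_je_j,\qquad x_1=0,\qquad x_{j+1}=x_j+\tau_j/|\tau_j| .
\]
Then $\tau_k=T_+e_+$, and every $\tau_j$ is within an angle $10^{-2}$ of $\alpha$. Give the segment $x_jx_{j+1}$ the tension $|\tau_j|$. Attach the rays $e_-$ at $x_1$, $e_j$ at $x_j$, and $e_+$ at $x_k$. This tree is balanced and trivalent, with angles larger than $80^\circ$.

The tree is embedded. Indeed, write points as $(z,x')\in\R\alpha\oplus\alpha^\perp$. The $j$th light ray lies on a cone $z-z_j=\mu_j|x'-x_j'|$, where $\mu_j$ is nondecreasing and $|\mu_j|<\frac19$. These cones are disjoint, because $z_j-z_i>|x_j'-x_i'|$ for $i<j$. The rest of the tree meets the $j$th cone only at $x_j$.

\emph{Step 3: the family.} Choose linear maps $Y_v\colon\R^{N-2}\to T_vM$ such that:
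\begin{enumerate}[(a)]
\item the image of $Y_v$ is complementary to the plane of any two edges at $v$, and to the plane of the three edges at each $x_j$;
\item for $\omega\ne0$, the Jacobi field along an edge $vw$ with boundary values $Y_v\omega$, $Y_w\omega$ has nowhere vanishing normal part.
\end{enumerate}
A generic choice works, since the non-injective maps $\R^{N-2}\to\R^{N-1}$ have codimension two. The receivers will come from the two light edges at $v_*$ that form a small angle, with arclength measured from the end near $v_*$. We take $s_0$ small. The sail is then close to a trapezoid in the plane of these two edges, and it meets no other edge.

Let $\varsigma\ll s_0$. We replace each vertex $v$ by a path $x_1,\dots,x_k$ of geodesic segments of length $\varsigma$, starting at $x_1=\exp_v(Y_v\omega)$, and attach the old edges as in Step 2. We mark the vertices $x_1$. Prescribe a tension for each old edge, and for the receivers at their initial point. Require balance at $x_1,\dots,x_{k-1}$, and the differential equations in (ii). For small $(\omega,\varsigma,\epsilon)$ this determines the net smoothly, by the implicit function theorem, because the edges are short.

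At $(\omega,\varsigma,\epsilon)=0$ the remaining forces, at the points $x_k$, are those of the graph of Step 1. By rigidity we can choose the tensions smoothly so that these forces are the restriction of a Killing field $\xi$. The forces produced by edges and by the geodesics of the sail annihilate $\K$. Testing with $\xi$ gives $\xi=0$. This proves (i) and (ii). The net is embedded for small $\varsigma>0$, since the model trees are embedded and their rays have distinct directions.

\emph{Step 4: properties (iii) and (iv).} Let $\varsigma$ be small and $(\omega,\epsilon)=0$. By (a) and (b), the derivative in $\omega$ is injective modulo the tangent line at points of edges, modulo the plane of the edges at vertices, and modulo the tangent plane at points of the sail. Since $\mathcal C$ is compact and embedded, (iii) holds for small $\epsilon_0$.

Let $u$ be as in (iv), and let $m$ be the maximum of $|u|$ over the vertices. Along each path $x_1,\dots,x_k$ the field $u$ varies by at most $C(\varsigma\mathcal Q)^{1/2}$. Integrate $\frac d{ds}\langle u,\gamma'\rangle$ along the old edges. This shows that the values $u(x_1)$ produce, on the graph of Step 1, elongations of size at most $C\big((\varsigma+\epsilon_0)\mathcal Q\big)^{1/2}+C(\varsigma+\epsilon_0)m$. Here $C$ is independent of $\varsigma$ and $\epsilon_0$. Rigidity gives $m^2\le C(\varsigma+\epsilon_0)\mathcal Q$. On each edge $\int|u|^2\le18\ell^2\int|\nabla_su|^2+6\ell m^2$. Choosing first $\varsigma$ and then $\epsilon_0$ small, we get (iv).
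\end{proof}

\section{The harp construction}\label{sec:harp}
We choose constants in the order
\[
\ell,\quad\text{the nets of Proposition~\ref{prop:net}},\quad\kappa,\quad T_0,\quad\kappa',\quad\Lambda,\quad S,\quad r_0 .
\]
The constants $\Lambda$ and $S$ are large and the others are small. Unless stated otherwise, $C$ and $c$ are independent of $\Lambda$, $S$ and $r_0$, and $C_0$ depends only on $(M,g)$. We set
\begin{equation}\label{eq:window}
\epsilon=\frac1{ST_0},\qquad t=t(r_0),\qquad\Big|\frac r{r_0}-1\Big|\le r_0t^{1/2}.
\end{equation}
The radius $r$ varies in this interval, and will be used to fix the volume. Since $n\ge3$ we have $r\le Ct^2$. Lengths and vectors are measured in the metric $r^{-2}g$, in which we look for $H=n$. Only the parameters $s$ and $\omega$ keep their original scale. Until Section~\ref{sub:proof} we fix $\omega$ and construct one harp.

\subsection{The mechanical model}
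We define a graph whose vertices are called \emph{cells} and whose edges are called \emph{bonds}. Its reference position is defined with $r=r_0$.

On each edge of $\mathcal N(\omega,\epsilon)$ put points $c_v^0$, the first and last at its ends, at consecutive distances $p(T_0T)(1+k)$. The number $k=O(r_0)$ depends only on the edge. These cells, with the bonds between consecutive ones, form the \emph{frame}. Its trivalent cells are the \emph{junctions}, and some of them are marked.

For each $s_j=s_0+jSr_0\in I$ we add a \emph{string}. There are at most $C/(Sr)$ of them. Take the frame cells nearest to $\gamma_1(s_j)$ and $\gamma_2(s_j)$. Let $v$ be one of them and $e$ the direction to the other. Let $F$ be the force $\ff$ of one of the frame bonds at $v$. The graph of $1+U_F$ about $c_v^0$ has a point $x$ near $e$ with outer normal $e$. We call $x-e$ the \emph{virtual center} of $v$; it is the center of the unit sphere tangent at $x$. Divide the geodesic between the two virtual centers into $m_j$ equal bonds, with $c/r\le m_j\le\ell/r$. The interior division points are the cells of the string. The first and last bonds are the \emph{attachments}, and we regard them as ending at the frame cells.

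We choose $m_j$ by rounding up or down the number that would give flux exactly $r_0$. By (D1), the two choices give fluxes $\hat f_j$ on opposite sides of $r_0$, within $Cr^2/t$ of it. Choosing them successively, we arrange that
\begin{equation}\label{eq:round}
\Big|\sum_{i\le j}(\hat f_i-r_0)\Big|\le Cr^2/t\qquad\text{for all }j .
\end{equation}

Now keep the reference points fixed and let $r$ be as in \eqref{eq:window}. For an oriented bond $b=(v,w)$ let $y_b^0$ be its reference vector. Let $P_b$ be parallel transport from $c_w^0$ to $c_v^0$ along the bond, through the virtual center if $b$ is an attachment. For a displacement $u_v\in T_{c_v^0}M$ put
\[
\delta_bu=P_bu_w-u_v,\qquad F_b=\ff(y_b^0+\delta_bu),\qquad F_b^0=\ff(y_b^0),
\]
and $f_b=|F_b^0|$, $t_b=t(f_b)$. The bond exerts the force $F_b$ on $v$ and the opposite force on $w$. We write $(\dive F)_v$ for the total force on $v$, so that $\sum_v\langle(\dive F)_v,u_v\rangle=-\sum_b\langle F_b,\delta_bu\rangle$. Let $f_v$ be the largest $f_b$ at $v$.

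Parallel transport makes each string Euclidean. Let $e_j$ be its direction, $f_j$ the common value of its $f_b$, and $\Delta_ju$ the difference of $u$ at its two ends. By (D1),
\begin{equation}\label{eq:dil}
|f_j-\hat f_j|\le Cr^2t^{-1/2}.
\end{equation}
On the frame $F_b^0=T_0T\gamma'+O(r)$. We write $\|u\|_\Fr$ for the maximum of $|u|$ on the frame, and $\sum_\Fr$ for sums over the frame. The \emph{loaded part} of the frame consists of the cells and bonds of the receivers at bounded distance from $\gamma_i(I)$.

\begin{lemma}\label{lem:ref}
The force $\dive F^0$ vanishes at all cells except the junctions and those of the loaded part. Its partial sums along a receiver are $O(r+r/(St))$. For every $u$,
\[
\Big|\sum_b\langle F_b^0,\delta_bu\rangle\Big|\le Cr\Big(\|u\|_\Fr+\sum_\Fr|\delta_bu|\Big)+Cr^2t^{-1/2}\sum_j|\langle\Delta_ju,e_j\rangle| .
\]
\end{lemma}
\begin{proof}
The first claim holds because elsewhere the cells are equally spaced on geodesics. The forces $r_0e_j$, placed at intervals $Sr_0$, are a Riemann sum for the load $T_0\epsilon=1/S$ in Proposition~\ref{prop:net}(ii). Their partial sums differ from the integrals of this load by $O(r)$. Together with $|f_j-r_0|\le Cr^2/t$, this gives the second claim.

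The $j$th string contributes $f_j\langle\Delta_ju,e_j\rangle$ to the left side of the inequality. The maximum and the total variation in $j$ of $\langle\Delta_ju,e_j\rangle$ are at most $C(\|u\|_\Fr+\sum_\Fr|\delta_bu|)$. If $f_j$ is replaced by $r_0$, the bound follows by testing Proposition~\ref{prop:net}(ii) with the interpolation of $u$. Replacing $r_0$ by $\hat f_j$ is handled by \eqref{eq:round} and summation by parts. Replacing $\hat f_j$ by $f_j$ gives the last term, by \eqref{eq:dil}.
\end{proof}

We measure errors by an \emph{amplitude}. With distances counted in bonds, put
\[
a_v=\begin{cases}20r_0+T_0\,2^{-\operatorname{dist}(v,\text{ junctions})}&\text{on the frame},\\ 20\big(r_0^2+r_0\,2^{-\operatorname{dist}(v,\text{ frame})}\big)&\text{on the strings}.\end{cases}
\]
Adjacent values differ by a factor at most $3$. Let $a_b$ be the larger value at the ends of $b$. Then $a_b\le Cf_b$, with $C$ independent of $T_0$.

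Let $\mathcal U$ be the space of displacements with $\sum_{\rm marked}\langle u,\xi\rangle=0$ for all $\xi\in\K$, and let $\Pi$ be the orthogonal projection onto $\mathcal U$. Each bond gets an additional variable $\sigma_b\perp y_b^0$, which will move its neck sideways. Let $\mathcal O_r$ be the bounded open set of $(u,\sigma)$, with $u\in\mathcal U$, for which all $F_b$ are defined and:
\begin{enumerate}[(B1)]
\item $|u_v|<\Lambda$ for all cells;
\item $\big||F_b|/f_b-1\big|<\frac1{10}$, and the angle between $F_b$ and $F_b^0$ is less than $t_b^{3/5}$;
\item $|F_b-F_b^0|<\kappa't$ on the loaded part;
\item at each cell that is not a junction, the sum of the two forces exerted by its own edge or string has norm less than $a_v$;
\item $|\sigma_b|<t_b^{5/8}a_b/f_b$.
\end{enumerate}
For large $S$ we have $(0,0)\in\mathcal O_r$, since the sum in (B4) is then $O(r/S)$ on the loaded part and zero elsewhere.

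\subsection{Gluing}
\begin{proposition}\label{prop:glue}
Given $\kappa$, the remaining constants can be chosen so that the following holds, for any $\Lambda$ and all large $S$. For $(u,\sigma)\in\overline{\mathcal O_r}$ there are a closed embedded hypersurface $\Sigma$, bounding a domain within distance $\Lambda+3$ of the reference cells, and vectors $g_b$, $R_v$, $\sigma_b'$. They depend continuously on $(r,u,\sigma)$ and have these properties.
\begin{enumerate}[(i)]
\item The components of $g_b$ along and orthogonal to $F_b$ satisfy
\[
|g_b^\parallel|\le\kappa a_b,\qquad|g_b^\perp|\le\kappa t_b^{3/5}a_b .
\]
Moreover $|\sigma_b'|\le\frac12t_b^{5/8}a_b/f_b$ and $|R_v|\le Cr^3+r^2f_v(C+C_0|u_v|)$.
\item If $\sigma=\sigma'$ and $\Pi\big(\dive(F+g)-R\big)=0$, then $\Sigma$ has constant mean curvature $n$.
\item The enclosed volume is $\sum_v\big(\mathcal V(|F_{b(v)}|)+O(a_v)\big)$, where $b(v)$ is a bond at $v$ in its own edge or string.
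\end{enumerate}
\end{proposition}
\begin{proof}
In this proof the constants are also independent of $T_0$ and $\kappa'$. Put $c_v=\exp_{c_v^0}u_v$, and identify the tangent spaces at $c_v$ and $c_v^0$ by parallel transport.

\emph{Step 1: the necks.} Let $b=(v,w)$ not be an attachment, and consider the unit spheres about $c_v$ and $c_w$. For a point $q$ near their gap, let $e_{b,v}$ and $e_{b,w}$ be the unit vectors at $q$ pointing to the nearest points of the two spheres. By the implicit function theorem there is a unique such point $q_b$, equidistant from the spheres, at which the projection of $e_{b,v}+e_{b,w}$ on $(y_b^0)^\perp$ is $\sigma_b$. Define $\tilde f_b$ by requiring $\frac12p(\tilde f_b)-1$ to be the common distance. Let $\tilde F_{v,b}$ be the vector of length $\tilde f_b$ at $c_v$ pointing to $q_b$.

The vector from $c_v$ to $c_w$ is $y_b^0+\delta_bu+O(r^2\Lambda^2)$. Hence $p(\tilde f_b)=p(|F_b|)+O(|\sigma_b|^2+r^2\Lambda^2)$, and the angle between $\tilde F_{v,b}$ and $F_b$ is $O(|\sigma_b|+r^2\Lambda^2)$.

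The \emph{body} $B_v$ of a cell is the radial graph of $1+\sum_b\chi_{v,b}U_{\tilde F_{v,b}}$, in normal coordinates at $c_v$. For a frame cell the attachment is omitted from the sum. The $\chi_{v,b}$ form a partition of unity on the sphere, with $\chi_{v,b}=1$ near the direction of $b$ and $\chi_{v,b}=0$ near the opposite direction. Near the direction of $b$ we continue $B_v$ as the exact Delaunay hypersurface, up to its waist, which is centered at $q_b$.

For an attachment we define $q_b$ and $\tilde f_b$ in the same way, using the body of the frame cell in place of its sphere. By (B3) and (D2), this body is within $C(\kappa't+r)$, in every $C^k$ norm near the attachment, of the graph used to define the virtual center, translated by $u_v$. That graph differs from the tangent unit sphere by $O(T_0)$ times the square of the distance from the point of tangency. By (B2) we get $p(\tilde f_b)=p(|F_b|)+O(\kappa't+t^{6/5})$, and the direction of the neck differs from that of $F_b$ by $O(|\sigma_b|+T_0t^{3/5}+\kappa't)$.

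In all cases, (D1) and (B5) show that the difference between $\tilde F_{v,b}$ and the force of $b$ on $v$ satisfies the bounds claimed for $g_b$ with $\kappa/2$ in place of $\kappa$, once $T_0$, $\kappa'$ and $r_0$ are small.

\emph{Step 2: the approximate solution.} Two Delaunay halves of the same flux meet at $q_b$, and their axes form an angle $O(|\sigma_b|)$. We join them by a cutoff at scale $t_b$.

It remains to define the frame side of an attachment. In coordinates at the point of $B_v$ nearest to $q_b$, let $z=h(x)$ be the body and $z=h_0(x)$ the tangent unit sphere. Let $z=h_0+h_1$ be the Delaunay half of flux $\tilde f_b$ whose bulge is centered at the center of this sphere. We use the graph of $h+h_1$. We cut off $h_1$ at a small fixed value of $|x|$, and cut off $h-h_0=O(T_0|x|^2)$ at $|x|\asymp t$.

The resulting hypersurface $\Sigma_0$ is embedded. To see this, take two cells whose reference points are within distance $3\Lambda$. If $S$ is large, Proposition~\ref{prop:net}(iii) shows that they lie on one edge or string, or on two that meet at distance at most $C\Lambda$ from them. By (B2), edges and strings stay in narrow cones about their reference directions. These form angles of at least $79^\circ$. So two such cells that are not joined by a bond have centers at distance more than $2.3$. All other pairs are far apart by (B1).

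Let $\rho$ be a smooth function on $\Sigma_0$ comparable to the minimum of $1$ and the distance to the nearest $q_b$. Let $a$ be comparable to $a_v$ on the cell $v$. Put $\mu=n-\frac52\in\left]0,n-2\right[$. Let $\|\varphi\|_{k,\mu}$ be the supremum of $a^{-1}\rho^\mu$ times the scale invariant $C^{k,1/2}$ norm of $\varphi$ at scale $\rho$. We claim that
\begin{equation}\label{eq:err}
\|H_{\Sigma_0}-n\|_{0,\mu+2}\le C .
\end{equation}
There are four sources of error, and each is at most $Ca\rho^{1/2-n}$.
\begin{itemize}
\item The curvature of $r^{-2}g$ contributes $O(r^2/\rho)$.
\item The partition of unity contributes $O(T_0)$ at a junction. At any other cell it contributes $O(a_v)$, by (D2) and (B4).
\item The cutoff at a waist contributes $O((|\sigma_b|+r^2)/t_b)$ where $\rho\asymp t_b$. This is admissible by (B5), since $a_bt_b^{1/2-n}\asymp(a_b/f_b)t_b^{-1/2}$.
\item On the frame side of an attachment, the graphs of $h_0$ and $h_0+h_1$ have $H=n$, and that of $h$ has $H=n+O(a)$. The cross terms and the cutoffs give $O(f_b\rho^{1-n})$ by (D2), and here $f_b\le a_b$.
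\end{itemize}

\emph{Step 3: solving modulo translations.} Let $\chi_v\ge0$ be a fixed bump function on the cell $v$, supported away from its necks. Let $\chi_b\ge0$ be a bump function at scale $t_b$ about the waist of $b$. Call a vector \emph{horizontal} at $b$ if it is orthogonal to $e_{b,v}-e_{b,w}$. For vectors $\beta_v$ and horizontal vectors $\beta_b$ set
\[
Z[\beta]=\sum_v\chi_v\langle\beta_v,\nu\rangle+\sum_bt_b^{-n}\chi_b\langle\beta_b,\nu\rangle ,
\]
where $\nu$ is the outer normal. Let $\mathcal L$ be the Jacobi operator of $\Sigma_0$. We claim that $\mathcal L\varphi=\psi+Z[\beta]$ has a unique solution $(\varphi,\beta)$ with $\varphi$ orthogonal in $L^2$ to the range of $Z$, and that
\begin{equation}\label{eq:lin}
\|\varphi\|_{2,\mu}+\max_v\frac{|\beta_v|}{a_v}+\max_b\frac{|\beta_b|}{a_bt_b^{1/2}}\le C\|\psi\|_{0,\mu+2}.
\end{equation}
By the Fredholm alternative it suffices to prove the estimate. Suppose that it fails along a sequence with $T_0,r\to0$. Normalize the left side to be $1$, so that $\|\psi\|_{0,\mu+2}\to0$. By Schauder estimates, one of $a^{-1}\rho^\mu|\varphi|$ and the normalized multipliers stays bounded below somewhere. Rescale by $\rho$ at that place and divide by $a\rho^{-\mu}$. Since adjacent amplitudes are comparable, we get a nonzero limit $(\varphi,\beta)$ with $|\varphi|\le C\rho^{-\mu}$, on one of three spaces.
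\begin{itemize}
\item On a punctured unit sphere, the singularities are removable because $\mu<n-2$. Testing $(\Delta+n)\varphi=\chi\langle\beta,\nu\rangle$ with $\langle\beta,\nu\rangle$ gives $\beta=0$. Then $\varphi$ is linear, and it vanishes by orthogonality.
\item On the catenoid, testing with $\langle\beta,\nu\rangle=O(\rho^{1-n})$ gives $\beta=0$. Then $\varphi=0$ by (D3) and orthogonality, because $\mu>0$.
\item On $\R^n\setminus\{0\}$, the function $\varphi$ is harmonic, and it vanishes because $0<\mu<n-2$.
\end{itemize}
This contradiction proves \eqref{eq:lin}.

Near the neck of $b$ we have $a\rho^{-\mu-1}\le C(a_b/f_b)t_b^{1/2}$, which is small. So the nonlinear part of the mean curvature of the normal graph of $\varphi$ has a small Lipschitz constant on bounded sets in these norms. By \eqref{eq:err}, \eqref{eq:lin} and the contraction principle, there is $\varphi$ with $\|\varphi\|_{2,\mu}\le C$ whose graph $\Sigma$ satisfies $H-n=Z[\beta]$ for some $\beta$. It depends continuously on the data. It is embedded, since $|\varphi|\ll t_b$ near the neck of $b$. Statement (iii) follows from (D1), (D2), (B4) and the bound on $\varphi$.

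\emph{Step 4: fluxes.} Let $K\subset\Sigma$ be a compact piece bounded by cross-sections $\gamma$ of necks, and let $\hat K$ be the solid that it bounds together with the spanning discs. For any vector field $Y$, the first variation formula gives
\begin{equation}\label{eq:first}
\int_K(H-n)\langle\nu,Y\rangle=\int_K\dive_KY-n\int_{\hat K}\dive Y-|S^{n-1}|\sum_\gamma\Fl(\gamma,Y),
\end{equation}
with fluxes oriented out of $K$.

On each side of the neck of $b$ take the cross-section at distance $\rho_b=f_b^{1/n}\le Ct_b^{2/3}$ from the axis. There the Delaunay half is a graph with slope $O(\rho_b)$. Adding a function $\phi$ with $|\nabla\phi|\le C\rho_b$ to this graph changes the axial flux by $O(\rho_b^{n-1}|\nabla\phi|)$, and the transversal flux by $O(\rho_b^{n}|\nabla\phi|+\rho_b^{n-1}|\phi|)$. For $\phi=\varphi$ these changes are $O(a_b\rho_b^{1/2})$ and $O(a_b\rho_b^{3/2})$. On the frame side of an attachment there is also $\phi=h-h_0$, which gives $O(f_b)$ and $O(f_b\rho_b)$. The metric contributes $O(r^2\rho_b^{n-1})$.

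Apply \eqref{eq:first} to the piece between the two cross-sections, with $Y$ horizontal and constant in normal coordinates at $q_b$. The left side vanishes for all such $Y$ exactly when $\beta_b=0$. By (D4), the right side is a nonzero multiple of $\tilde f_b\langle e_{b,v}+e_{b,w},Y\rangle+O(a_bt_b^{2/3}|Y|)$. The vector $e_{b,v}+e_{b,w}$ is horizontal and projects to $\sigma_b$. Hence $\beta_b=0$ is equivalent to an equation $\sigma_b=\sigma_b'$ with $|\sigma_b'|\le Ct_b^{2/3}a_b/f_b$. Since $\frac23>\frac58$, this is the claimed bound.

Now keep one cross-section $\gamma_b$ for each bond, on the string side if $b$ is an attachment. Define $g_b$ by requiring $F_b+g_b$ to be the flux through $\gamma_b$, computed with fields that are constant in normal coordinates at the center on that side. By (D4), Step 1 and the estimates above, $g_b$ satisfies (i).

The $\gamma_b$ cut $\Sigma$ into pieces $K_v$. Define $R_v$ by
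\begin{equation}\label{eq:R}
\big\langle\dive(F+g)_v-R_v,Y\big\rangle=-\frac1{|S^{n-1}|}\int_{K_v}(H-n)\langle\nu,Y\rangle
\end{equation}
for all $Y$ constant in normal coordinates at $c_v$. By \eqref{eq:first}, $R_v$ has two parts.

The first part consists of the two divergence integrals. In normal coordinates $x$ we have $\nabla Y=r^2L(x)+O(r^3)$, with $L$ linear. On the unit sphere and the unit ball the term $L$ integrates to zero, by the symmetry $x\mapsto-x$. The piece $K_v$ differs from the sphere by neck regions of area $O(f_v)$ and by a graph of $W^{1,1}$ norm $O(f_v)$. So this part is $O(r^3+r^2f_v)$.

The second part comes from the $\gamma_b$ whose flux was defined from the other center. On $\gamma_b$ the two extensions of $Y$ differ by a constant vector of size $O(r^2)$ plus $O(r^2\rho_b)$. This changes the flux by $O(r^2f_b+r^2\rho_b^n)=O(r^2f_b)$. Finally, the identification with the reference tangent spaces introduces the holonomy of a quadrilateral of area $O(1+|u_v|)$. This contributes at most $C_0r^2f_v(1+|u_v|)$, and completes (i).

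\emph{Step 5: proof of (ii).} Under the assumptions of (ii), all $\beta_b$ vanish. The vector $\dive(F+g)_v-R_v$ is the value of some $\xi\in\K$ at the marked cells, and it is zero at the others. By \eqref{eq:R}, $\beta_v=0$ at unmarked cells, and $|\beta_v|\le C|\xi(c_v^0)|$ at marked ones. Since $\xi$ is a Killing field, $\int_\Sigma(H-n)\langle\nu,\xi\rangle=0$. On each cell $\xi$ is constant up to $O(\Lambda r)\sup|\xi|$. So \eqref{eq:R} gives $\sum_{\rm marked}|\xi|^2\le C\Lambda r\sup|\xi|^2$. By Proposition~\ref{prop:net}(iv), $\xi=0$. Hence $\beta=0$.
\end{proof}

\subsection{The a priori estimate}
For $\lambda\in[0,1]$ put $\Phi_b=F_b+\lambda g_b$, and consider on $\overline{\mathcal O_r}$ the map
\[
\mathfrak F_\lambda(u,\sigma)=\Big(\Pi\big[\dive\Phi-(1-\lambda)\dive F^0-\lambda R\big],\ \sigma-\lambda\sigma'\Big).
\]

\begin{proposition}\label{prop:apriori}
For a suitable choice of the constants, $\mathfrak F_\lambda$ has no zeros on $\partial\mathcal O_r$. At every zero, $\big||F_b|-r_0\big|\le C(r^2/t+a_b)$ on the strings and $|F_b-F_b^0|\le C(t+a_b)$ on the frame.
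\end{proposition}
\begin{proof}
Let $(u,\sigma)\in\overline{\mathcal O_r}$ be a zero. At unmarked cells
\begin{equation}\label{eq:bal}
\dive(\Phi-F^0)=\lambda(R-\dive F^0),
\end{equation}
and at marked cells this holds up to the values of a Killing field.

\emph{Step 1: the strings.} Fix a string. Orient its bonds consistently, and now use $\parallel$ and $\perp$ with respect to $e_j$. By (B2), the bounds on $g_b$ persist up to a factor $2$. Let $\Phi_j$ be the value of $\Phi_b$ on the first bond, and let $\|u\|_j$ be the maximum of $|u|$ on the string and its ends. Since $m_j\le\ell/r$, summing \eqref{eq:bal} gives
\begin{equation}\label{eq:drift}
|\Phi_b-\Phi_j|\le\varrho_j:=r^2\big(C+C_0\ell\|u\|_j\big).
\end{equation}
Also $\sum a_b\le Cr$ over the string.

We have $(\delta_bu)^\perp=q_bF_b^\perp$, where $q_b=p(|F_b|)/|F_b|$ lies between $1/r$ and $3/r$. Thus
\[
(\delta_bu)^\perp=q_b\Phi_j^\perp+\mathrm{err}_b,\qquad\sum_b|\mathrm{err}_b|\le C+C_0\ell^2\|u\|_j .
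\]
The sum of the left sides is $(\Delta_ju)^\perp$. This determines $\Phi_j^\perp$, and shows that $|\Phi_j^\perp|\sum q_b$ and $\max|u^\perp|$ are at most $C(1+\|u\|_\Fr)+C_0\ell^2\|u\|_j$. In particular, the angle between $F_b$ and $e_j$ is $\theta_b\le C(r\Lambda+t^{3/5}a_b/r)$.

By (D1), the axial component of the bond vector is $p(|\Phi_j|)+O\big(t(\varrho_j+a_b)/r+\theta_b^2\big)$. The sum of these errors over the string is $O(\Lambda t)$. Hence $u^\parallel$ is affine along the string up to $O(\Lambda t)$. For small $\ell$ we conclude that
\begin{equation}\label{eq:string}
\begin{gathered}
\|u\|_j\le C(1+\|u\|_\Fr),\qquad\varrho_j+|\Phi_j^\perp|\le Cr^2(1+\|u\|_\Fr),\\
|\Phi_j|-f_j=k_j\big((\Delta_ju)^\parallel+O(\Lambda t)\big),\qquad k_j\asymp r^2/t .
\end{gathered}
\end{equation}
The last relation is the mean value theorem for $p$. It says that the string is a spring with \emph{positive} stiffness $k_j$.

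\emph{Step 2: the frame.} On frame bonds put $G_b=\Phi_b-F_b^0$, and split
\[
\delta_bu=\hat\delta_b+\eta_b,\qquad\hat\delta_b=\ff^{-1}(\Phi_b)-y_b^0 .
\]
Then $|\eta_b|\le Ca_b$, so $\sum_\Fr|\eta_b|\le C$. Define $E\ge0$ by $rE^2=\sum_\Fr\langle G_b,\hat\delta_b\rangle$. By \eqref{eq:coer},
\begin{equation}\label{eq:E1}
\sum_\Fr|G_b|^2\le CrE^2,\qquad\sum_\Fr|\delta_bu|\le C(1+E).
\end{equation}

Write $u=u'+u''$ on the frame, where $u''$ vanishes at the junctions and $\delta_bu''$ is $\eta_b$ minus its average over the edge. Then $|u''|\le C$ and $\delta_bu'=\hat\delta_b+O(r)$. Take $T_0$ so small that $t_b\le\epsilon_0$. Apply Proposition~\ref{prop:net}(iv) to the interpolation of $u'$, and use \eqref{eq:coer}. This gives
\begin{equation}\label{eq:E2}
\|u\|_\Fr\le C(1+E),\qquad r^2\sum_\Fr f_v|u_v|^2\le C_0\ell^2rE^2+Cr(1+E).
\end{equation}

Each edge has, at each end, a stretch of at least $c/r$ bonds outside the loaded part. Along it $G_b$ varies by at most $\sum|R_v|\le Cr(1+E)$. By \eqref{eq:E1}, $|G_b|\le Cr(1+E)$ there. Outside these stretches $|\eta_b|\le Cr$. Therefore
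\begin{equation}\label{eq:E3}
\sum_\Fr|\langle G_b,\eta_b\rangle|\le Cr(1+E).
\end{equation}

\emph{Step 3: the energy identity.} Multiply \eqref{eq:bal} by $u_v$ and sum over the frame. The Killing term drops out because $u\in\mathcal U$. Using \eqref{eq:drift} to compare the two ends of each string, we get
\begin{multline*}
\sum_\Fr\langle G_b,\delta_bu\rangle+\sum_j\langle\Phi_j-f_je_j,\Delta_ju\rangle\\
\le\Big|\sum_b\langle F_b^0,\delta_bu\rangle\Big|+\sum_\Fr|R_v||u_v|+\|u\|_\Fr\sum_j\varrho_j .
\end{multline*}
Put $D=(r^2/t)\sum_j\big((\Delta_ju)^\parallel\big)^2$, and recall that there are at most $C/(Sr)$ strings. We estimate the five terms in turn.
\begin{itemize}
\item By \eqref{eq:E3}, the first is at least $rE^2-Cr(1+E)$.
\item By \eqref{eq:string}, the second is at least $cD-C(r/S)(1+E^2)-o(r)$.
\item By Lemma~\ref{lem:ref}, the third is at most $Cr(1+E)+\frac c2D+Cr/S$.
\item By \eqref{eq:E2}, the fourth is at most $C_0\ell^2rE^2+Cr(1+E)$.
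\item The fifth is at most $C(r/S)(1+E^2)$.
\end{itemize}
We fix $\ell$ with $C_0\ell^2\le\frac14$ and take $S$ large. Then $E\le C$. By \eqref{eq:E2} and \eqref{eq:string},
\[
|u_v|\le C\quad\text{for all cells},
\]
with $C$ independent of $\Lambda$ and $S$. We fix $\Lambda$ larger than this constant. Then (B1) is strict.

\emph{Step 4: the other inequalities.} Now \eqref{eq:string} gives $|\Phi_j-f_je_j|\le Cr^2/t$. Summing \eqref{eq:bal} along the edges, with Lemma~\ref{lem:ref}, we find on the frame
\[
|G_b|\le Cr+\frac{Cr}{St}\le Cr+\frac{Ct}S .
\]
Since $F_b-F_b^0=G_b-\lambda g_b$, and $a_b\le Cr$ on the loaded part, (B3) is strict for large $S$. These bounds also give the last assertion of the proposition.

On all bonds, $|\Phi_b-F_b^0|/f_b$ tends to zero with $r_0$, and the angle between $\Phi_b$ and $F_b^0$ is $o(t_b^{3/5})$. So (B2) is strict if $\kappa\max_b(a_b/f_b)$ is small. This condition on $\kappa$ depends only on the nets.

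By \eqref{eq:bal}, the sum in (B4) is at most $18\kappa a_v+3r$ on the frame and $18\kappa a_v+Cr^3$ on the strings. Both are less than $a_v$. Finally, (B5) is strict because $\sigma=\lambda\sigma'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:proof}
Fix all constants except $r_0$, and put $r_0=n/H_0$. From now on constants may depend on $S$.

By \eqref{eq:mono}, for $u\neq0$ in $\mathcal U$ we have
\[
-\big\langle\Pi\dive(F-F^0),u\big\rangle=\sum_b\langle F_b-F_b^0,\delta_bu\rangle>0 .
\]
The inequality is strict because $\delta_bu\equiv0$ implies $u=0$, by Proposition~\ref{prop:net}(iv). So the linear homotopy from $\mathfrak F_0$ to $(u,\sigma)\mapsto(-u,\sigma)$ vanishes only at $(0,0)\in\mathcal O_r$. By Proposition~\ref{prop:apriori}, $\mathfrak F_1$ has degree $\pm1$ on $\mathcal O_r$ for every $r$ in the interval \eqref{eq:window}. By Proposition~\ref{prop:glue}(ii), each zero of $\mathfrak F_1$ gives a CMC boundary with mean curvature $n/r$ in the metric $g$.

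We compute its volume. Let $w_\omega$ be $r_0^N$ times the sum of $\mathcal V(r_0)$ over the string cells and of $\mathcal V(f_{b(v)})$, taken at $r=r_0$, over the frame cells. The number of string cells is comparable to $r_0^{-2}$, and the frame has $O(1/r_0)$ cells. So $w_\omega\asymp r_0^{N-2}$. By Proposition~\ref{prop:glue}(iii), Proposition~\ref{prop:apriori} and (D1), the volume enclosed in the metric $g$ is
\begin{equation}\label{eq:vol}
(r/r_0)^Nw_\omega\big(1+O(r^2/t+rt)\big)=(r/r_0)^Nw_\omega\big(1+O(r_0t)\big).
\end{equation}

Now let $\omega$ range over the set $\mathcal Y$ of points of $Sr_0\mathbb Z^{N-2}$ with $|\omega|\le\epsilon_0$. By Proposition~\ref{prop:net}(iii), the reference cells for different $\omega$ are at distance at least $cS$, with $c$ independent of $S$. Since $S$ was chosen after $\Lambda$, we may assume that the corresponding domains have disjoint closures. The set $\mathcal Y$ has about $r_0^{2-N}$ elements. Hence $\sum_{\mathcal Y}w_\omega\ge3V^*$ for a constant $V^*>0$ independent of $r_0$.

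Let $0<V<V^*$. Choose $\mathcal Y_1\subset\mathcal Y$ with total weight between $V/2$ and $V$. It has at least $cr_0^{2-N}$ elements, with $c$ depending on $V$. Every subset of $\mathcal Y_1$ can be completed, by points outside $\mathcal Y_1$, to a set $\mathcal Y'$ with
\[
\sum_{\omega\in\mathcal Y'}w_\omega=V+O(r_0^{N-2})=V+O(r_0^2).
\]

Consider the product over $\omega\in\mathcal Y'$ of the maps $\mathfrak F_1$, with a common value of $r$. It has degree $\pm1$ for each $r$, and no zeros on the boundary. By the Leray--Schauder continuation principle \cite{LS34}, there is a connected set of zeros that meets both ends of the interval \eqref{eq:window}. By \eqref{eq:vol}, the total enclosed volume at these ends is
\[
V\big(1\pm Nr_0t^{1/2}+O(r_0t)\big).
\]
The volume is continuous, so at some zero it equals $V$. The union of the corresponding domains solves Problem \eqref{eq:P}. Its mean curvature is $n/r=H_0+O(t^{1/2})$.

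Different sets $\mathcal Y'$ give different domains. So we have found at least $2^{\#\mathcal Y_1}\ge\exp(cH_0^{N-2})$ solutions. \qed

\section{The remaining cases}\label{sec:open}
Theorem~\ref{thm:main} does not give the conjecture for all volumes. The harps are far apart compared with the radius of the balls, so $V^*$ is a small fraction of $\vol_g(M)$. The case $N=3$ is not treated either. We used $n\ge3$ in (D1), (D3), in the choice of the weight $\mu$, and through the inequality $r\le Ct^2$.

Our boundaries have many components, and the proof does not show that they are nondegenerate. Nondegeneracy is what one needs in order to pass back to the Van der Waals-Cahn-Hilliard equation by the theorem of Pacard and Ritor\'e \cite{PR03}.

\begin{thebibliography}{BNOP22}
\bibitem[AMPW16]{AMPW16} W. Ao, M. Musso, F. Pacard, J. Wei. Solutions without any symmetry for semilinear elliptic problems. \emph{J. Funct. Anal.} 270 (2016), 884--956.
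\bibitem[BK21]{BK21} C. Breiner, N. Kapouleas. Complete constant mean curvature hypersurfaces in Euclidean space of dimension four or higher. \emph{Amer. J. Math.} 143 (2021), 1161--1259.
\bibitem[BM12]{BM12} A. Butscher, R. Mazzeo. CMC hypersurfaces condensing to geodesic segments and rays in Riemannian manifolds. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 11 (2012), 653--706.
\bibitem[BNOP22]{BNOP22} V. Benci, S. Nardulli, L. E. Osorio Acevedo, P. Piccione. Lusternik--Schnirelman and Morse theory for the Van der Waals--Cahn--Hilliard equation with volume constraint. \emph{Nonlinear Anal.} 220 (2022), 112851. arXiv:2007.07024.
\bibitem[CW96]{CW96} R. Connelly, W. Whiteley. Second-order rigidity and prestress stability for tensegrity frameworks. \emph{SIAM J. Discrete Math.} 9 (1996), 453--491.
\bibitem[Dey23]{Dey23} A. Dey. Existence of multiple closed CMC hypersurfaces with small mean curvature. \emph{J. Differential Geom.} 125 (2023), 379--403.
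\bibitem[HT00]{HT00} J. E. Hutchinson, Y. Tonegawa. Convergence of phase interfaces in the van der Waals-Cahn-Hilliard theory. \emph{Calc. Var. Partial Differential Equations} 10 (2000), 49--84.
\bibitem[Kap90]{Kap90} N. Kapouleas. Complete constant mean curvature surfaces in Euclidean three-space. \emph{Ann. of Math.} 131 (1990), 239--330.
\bibitem[KKS89]{KKS89} N. Korevaar, R. Kusner, B. Solomon. The structure of complete embedded surfaces with constant mean curvature. \emph{J. Differential Geom.} 30 (1989), 465--503.
\bibitem[LS34]{LS34} J. Leray, J. Schauder. Topologie et \'equations fonctionnelles. \emph{Ann. Sci. \'Ecole Norm. Sup.} 51 (1934), 45--78.
\bibitem[MN17]{MN17} F. C. Marques, A. Neves. Existence of infinitely many minimal hypersurfaces in positive Ricci curvature. \emph{Invent. Math.} 209 (2017), 577--616.
\bibitem[MP01]{MP01} R. Mazzeo, F. Pacard. Constant mean curvature surfaces with Delaunay ends. \emph{Comm. Anal. Geom.} 9 (2001), 169--237.
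\bibitem[MP05]{MP05} R. Mazzeo, F. Pacard. Foliations by constant mean curvature tubes. \emph{Comm. Anal. Geom.} 13 (2005), 633--670.
\bibitem[MZ24]{MZ24} L. Mazurowski, X. Zhou. Infinitely many half-volume constant mean curvature hypersurfaces via min-max theory. Preprint, 2024.
\bibitem[Nar09]{Nar09} S. Nardulli. The isoperimetric profile of a smooth Riemannian manifold for small volumes. \emph{Ann. Global Anal. Geom.} 36 (2009), 111--131.
\bibitem[PR03]{PR03} F. Pacard, M. Ritor\'e. From constant mean curvature hypersurfaces to the gradient theory of phase transitions. \emph{J. Differential Geom.} 64 (2003), 359--423.
\bibitem[PX09]{PX09} F. Pacard, X. Xu. Constant mean curvature spheres in Riemannian manifolds. \emph{Manuscripta Math.} 128 (2009), 275--295.
\bibitem[Son23]{Son23} A. Song. Existence of infinitely many minimal hypersurfaces in closed manifolds. \emph{Ann. of Math.} 197 (2023), 859--895.
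\bibitem[Tal26]{Tal26} T. Talipov. Equivalence of Almgren-Pitts and phase-transition half-volume spectra. arXiv:2604.01091.
\bibitem[Ye91]{Ye91} R. Ye. Foliation by constant mean curvature spheres. \emph{Pacific J. Math.} 147 (1991), 381--396.
\bibitem[ZZ19]{ZZ19} X. Zhou, J. J. Zhu. Min-max theory for constant mean curvature hypersurfaces. \emph{Invent. Math.} 218 (2019), 441--490.
\end{thebibliography}
\end{document}
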